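\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}\def\Q{\mathbf{Q}}\def\Fp{\mathbf{F}_p}
\def\Zp{\Z_p}\def\Qp{\Q_p}\def\N{\mathbf{N}}
\def\E{\mathbf{E}}\def\e{\mathbf{e}}\def\ba{\mathbf{a}}
\def\cO{\mathcal{O}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}\def\cS{\mathcal{S}}\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}\def\cX{\mathcal{X}}
\def\fa{\mathfrak{a}}\def\fc{\mathfrak{c}}\def\ff{\mathfrak{f}}\def\fq{\mathfrak{q}}
\def\Gal{\mathrm{Gal}}\def\Hom{\mathrm{Hom}}\def\Sel{\mathrm{Sel}}
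\def\ord{\mathrm{ord}}\def\bias{\mathrm{bias}}\def\corank{\mathrm{corank}}
\def\rank{\mathrm{rank}}\def\ur{\mathrm{ur}}\def\tr{\mathrm{tr}}
\def\bmu{\boldsymbol{\mu}}\def\tp{{\mathsf T}}

\title{Finding exact Selmer rank in dihedral extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the lower bound of Mazur and Rubin for Selmer ranks in dihedral
extensions is almost always sharp.

Let $E$ be an elliptic curve over a number field $k$, let $K$ be any quadratic
extension of $k$, and let $p$ be an odd prime satisfying a mild condition on
$E[p]$. For an ideal $\fc$ of $k$ prime to $p$ and to the conductor of $E$, let
$K[\fc]$ be the maximal dihedral $p$-extension of $K$ of conductor dividing $\fc$.
We prove that for almost all $\fc$ the $p^\infty$-Selmer corank of $E$ over $K[\fc]$
is asymptotic to $[K[\fc]:K]$ if the corank over $K$ is odd, and is
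$o([K[\fc]:K])$ if it is even. We also determine the corank exactly for $100\%$ of
the dihedral extensions with a given Galois group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $E$ be an elliptic curve over a number field $k$, let $K$ be a quadratic
extension of $k$ with nontrivial automorphism $c$, and let $p$ be an odd prime.
Call an abelian $p$-extension $F/K$ \emph{dihedral} if $F/k$ is Galois and $c$
inverts $\Gal(F/K)$. Write $r_p(E/F)$ for the $\Zp$-corank of
$\Sel_{p^\infty}(E/F)$, and define $\nu\in\{0,1\}$ by $\nu\equiv r_p(E/K)\pmod 2$.

Suppose that $F/K$ is dihedral and unramified at $p$ and at the primes of bad
reduction. Using their arithmetic local constants, Mazur and Rubin
(\cite{MR1} Theorem 7.1) proved that the multiplicity $r(\chi)$ in the Selmer group
of each character $\chi$ of $\Gal(F/K)$ is congruent to $\nu$ modulo $2$. Hence
$$r_p(E/F)\ge \nu\,[F:K].$$
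A parity argument cannot give an upper bound. One expects, however, that the sign
of the functional equation is the only systematic source of Selmer classes, so
that $r(\chi)=\nu$ for almost all $\chi$. In this paper we prove this, for
arbitrary $K/k$, under the following hypothesis.
\begin{itemize}
\item[$(*)$] $E[p]$ is an absolutely irreducible $G_K$-module, and some element
of $G_k$ outside $G_K$ has eigenvalues $1$ and $-1$ on $E[p]$.
\end{itemize}
The second condition is automatic if a real place of $k$ becomes complex in $K$.
If $E$ has no complex multiplication, then by \cite{Se} the hypothesis holds for
all but finitely many $p$.

For an ideal $\fc$ of $k$, let $K[\fc]$ be the maximal dihedral $p$-extension of $K$
of conductor dividing $\fc$. We prove (see Theorem \ref{mainII}):

\begin{introthm}\label{thma}
Assume $(*)$. Among the ideals of $k$ prime to $p$ and to the conductor of $E$,
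there is a set of natural density one along which
$$r_p(E/K[\fc])=(\nu+o(1))\,[K[\fc]:K].$$
\end{introthm}

The characters that matter in Theorem \ref{thma} have unbounded order. If the
Galois group is fixed, there is no error term. We order dihedral extensions $F/K$
by the norm of the product of the primes of $k$ above which $F/K$ ramifies
(see Theorem \ref{mainI}).

\begin{introthm}\label{thmb}
Assume $(*)$, and let $\Gamma$ be a nontrivial finite abelian $p$-group. Among the
dihedral extensions $F/K$ with group $\Gamma$ that are unramified at $p$ and at the
primes of bad reduction, $100\%$ satisfy
$$r_p(E/F)=r_p(E/K)+\nu\,([F:K]-1).$$
If $\nu=0$, then $\rank\,E(F)=\rank\,E(K)$ for $100\%$ of them.
\end{introthm}

The restrictions on ramification serve only to fix the parity; our bound
$r(\chi)\le1$ does not need them. We assume nothing about modularity, about the
reduction of $E$ at $p$, or about the size of $r_p(E/K)$. Finiteness of
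Shafarevich--Tate groups, which has recently been announced by OpenAI (see the
account in \cite{Ge}), turns both theorems into statements about Mordell--Weil
ranks. We do not use it.

The model for such results is the work of Cornut and Vatsal \cite{Co,V,CV}, where
$K/k$ is a CM extension and the conductor runs through the powers of one prime.
Their proofs depend on CM points. For general $K/k$, Mazur and Rubin obtained
equality when $\Sel_{p^\infty}(E/K)\cong\Qp/\Zp$ and passing to $F$ changes no local
condition (\cite{MR1} Theorem 7.3). For $\Gamma=\Z/3\Z$, Keliher and Park \cite{KP}
showed, under technical hypotheses and in a nonstandard ordering, that the rank
grows by at most one in at least $31.95\%$ of the corresponding cubic fields.
Kriz and Nordentoft \cite{KN} have announced quantitative nonvanishing results for
ring class twists over quadratic fields.

The closest precedent is Smith's theorem \cite{Sm1,Sm2} on Selmer groups of twists
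by characters of a fixed prime degree of the ground field (see also \cite{KoP}).
That theorem includes self-dual families only for $p=2$, and does not treat
dihedral characters or characters of growing order. We take from it several basic
ideas: dividing a family into product sets, exchanging primes that the other
ramified primes cannot tell apart, and controlling iterated differences by
bilinear estimates for symbols.

\subsection*{Outline of the proofs}
We fix the approximate size and the Frobenius class of each prime dividing the
conductor, and choose the primes at random (\S\ref{boxes}). Two kinds of primes
play a role. One kind consists of Kolyvagin's inert primes. The other consists of
the \emph{silent} primes (the name is from \cite{MR2}), where the local cohomology of
$E[p]$ vanishes.

In \S\ref{var} we use the Kolyvagin primes to show that the residual Selmer group
attached to $\chi$ is usually of bounded dimension. This is a Markov chain argument
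in the manner of \cite{SD,KMR}.

Exchanging silent primes moves $\chi$ through a finite grid of characters
$\chi\psi$, all with the same local conditions. Their Selmer groups are therefore
governed by the specializations $\psi(\Phi)$ of a single matrix $\Phi$ of bounded size
over a group ring. (Group rings built from silent primes are used on the analytic
side in \cite{KN}.) We know $\Phi$ only modulo a uniformizer. The first main
point is that this suffices: if the reduction of $\Phi$ is quasirandom, then
\emph{every} lift has corank at most one at most $\psi$ (Proposition \ref{lift}).
No higher Cassels--Tate pairings are needed. Characters of large order are handled
by choosing silent primes at which $\chi$ is nearly totally ramified.

The second main point is the description of the reduction of $\Phi$ in
\S\ref{matrix}. Its entries are symbols between pairs of Kolyvagin primes. They
obey two symmetries, one from global reciprocity and one from $c$, and are
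otherwise equidistributed. These symmetries permit a kernel of dimension one,
but not of dimension two.

The main theorems are proved in \S\ref{main}, and \S\ref{special} contains some
applications. The analytic estimates are in two appendices.

\subsection*{Generalizations}
We work throughout with a symplectic Galois representation, so the results also
apply to abelian varieties and to Bloch--Kato Selmer groups of higher weight.

The method has limits. It says nothing about an individual conductor, or about
characters whose order is not a power of $p$. It gives the Selmer analogue of the
theorem of Cornut and Vatsal, for arbitrary $K/k$, on almost every tame branch
(Corollary \ref{vertical}), but not on a prescribed one.

\subsection*{Notation}
Let $\eta$ be the quadratic character of $K/k$, and $\N$ the absolute norm.
For a set $\Sigma$ of places, $k_\Sigma$ is the maximal extension of $k$ unramified
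outside $\Sigma$. The \emph{singular part} of a local cohomology class is its image
in $H^1_s:=H^1/H^1_{\ur}$. A subspace is \emph{Lagrangian} if it is its own
orthogonal complement. We write $\E$ for expectation, and $\e(t):=e^{2\pi it/p}$ for
$t\in\Fp$.

\section{Matrices over group rings}\label{rings}

Let $\cO$ be the ring of integers of a totally ramified finite extension of $\Qp$,
with uniformizer $\varpi$. Let $\tilde G$ be a finite abelian $p$-group,
$G:=\tilde G/\tilde G^p$, and $\Lambda:=\Fp[G]$. Fix positive integers $N$ and $J$, with
$J$ even. For $1\le j\le J$ fix a root of unity $\zeta_j\in\cO$ of order $p^{e_j}>1$,
and homomorphisms $h_{j,1},\dots,h_{j,N}:\tilde G\to\Z/p^{e_j}\Z$. Each
$\ba=(a_j)\in\{1,\dots,N\}^J$ gives a character
$$\psi_\ba(g):=\prod_j\zeta_j^{h_{j,a_j}(g)}.$$
Below, $\ba$ and $\ba'$ are independent and uniformly distributed.

For $I\subset\{1,\dots,J\}$, let $\ba^I$ be obtained from $\ba$ by substituting $a'_i$
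for $a_i$ when $i\in I$. If $u$ is a function of $\ba$ of absolute value one, then $j$
applications of the Cauchy--Schwarz inequality give the familiar box inequality
\begin{equation}\label{box}
|\E\,u(\ba)|^{2^j}\le \E\prod_{I\subset\{1,\dots,j\}}u(\ba^I)^{(-1)^{|I|}}.
\end{equation}

\begin{defn}\label{generic}
For $g\in G$ let $\Pi_j(g):=\prod_{i\le j}(h_{i,a_i}(g)-h_{i,a'_i}(g))\in\Fp$.
For $f=\sum f_g\,g\in\Lambda$ put
$$\bias_j(f):=\E\,\e\Bigl(\sum_g f_g\Pi_j(g)\Bigr).$$
This has the form of the right side of \eqref{box}, so it is nonnegative.

Suppose $\Phi\in M_b(\cO[\tilde G])$, with image $\bar\Phi\in M_b(\Lambda)$ and augmentation
$\Phi_0\in M_b(\Fp)$. For $0<\delta<1$, we say that $\Phi$ is \emph{$\delta$-generic} if the
following holds. For every nonzero $x\in\Fp^b$ with $x^\tp\Phi_0=0$ and every plane
$Y\subset\ker\Phi_0$, there are $y\in Y$ and $\varepsilon=\pm1$ such that
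$\bias_j(t\,x^\tp\bar\Phi y)\le\delta$ for all $t\in\Fp^\times$ and all $j\le J$ with
$(-1)^j=\varepsilon$.
\end{defn}

Let $\pi_j:=\prod_{i\le j}(\zeta_i-1)$ and $\fa_j:=\pi_j\cO$.

\begin{prop}\label{lift}
If $\Phi$ is $\delta$-generic, then
$$\Pr(\corank\,\psi_\ba(\Phi)\ge2)\le 4b/J+4\,[\cO:\fa_J]^{b^2}\delta^{2^{-J}}.$$
\end{prop}

\begin{proof}
Suppose $A\in M_b(\cO)$ and $\fa$ is a nonzero proper ideal. Let $\rho(A,\fa)$ be the
number of elementary divisors of $A$ that lie in $\fa$. Diagonalizing $A$ shows two
things. First, the reductions modulo $\varpi$ of the left and right kernels of $A$
modulo $\fa$ both have dimension $\rho(A,\fa)$. Second,
\begin{equation}\label{drop}
x^\tp A\equiv0,\ \ Ay\equiv0\pmod{\fa},\ \ x^\tp Ay\notin\varpi\fa
\quad\Longrightarrow\quad \rho(A,\varpi\fa)<\rho(A,\fa).
\end{equation}

Take $A=\psi_\ba(\Phi)$. Let $Y'_j$ and $Y_j$ be the reduced left and right kernels
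modulo $\fa_j$, and $\rho_j$ their dimension; put $\fa_{J+1}:=\varpi\fa_J$. These spaces
decrease with $j$ and lie in the kernels of $\Phi_0$. Call $j\le J$ \emph{live} for
$\ba$ if there are $x\in Y'_j$ and $y\in Y_j$ with $\bias_j(t\,x^\tp\bar\Phi y)\le\delta$ for
all $t\ne0$. This depends only on $A$ modulo $\fa_j$. If $\corank\,A\ge2$, then
Definition \ref{generic}, applied inside $Y'_J$ and $Y_J$, shows that at least $J/2$
indices are live.

Fix $j$ and a class $A_0\in M_b(\cO/\fa_j)$ that makes $j$ live, and lift the
corresponding $x$ and $y$ to vectors in $\cO^b$ that lie in the kernels of $A_0$.
Let $\theta$ be an additive character of $\cO/\varpi\fa_j$ with
$\theta(\pi_jz)=\e(z\bmod\varpi)$. Then
$$\Pr(A\equiv A_0,\ x^\tp Ay\in\varpi\fa_j)
=\frac1p\sum_{t=0}^{p-1}\E\bigl[1_{A\equiv A_0}\,\theta(t\,x^\tp Ay)\bigr].$$
The function $1_{A\equiv A_0}$ is the average of $\theta'(A-A_0)$ over the additive
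characters $\theta'$ of $M_b(\cO/\fa_j)$. For every $g\in\tilde G$,
$$\sum_{I\subset\{1,\dots,j\}}(-1)^{|I|}\psi_{\ba^I}(g)\equiv\pi_j\,\Pi_j(g)\pmod{\varpi\fa_j}.$$
So if we apply \eqref{box} to $\theta'(A-A_0)\theta(t\,x^\tp Ay)$, the character $\theta'$
disappears and the right side is $\bias_j(t\,x^\tp\bar\Phi y)$. Each term with $t\neq0$ is
therefore at most $\delta^{2^{-j}}$ in absolute value. Summing over $A_0$ and using
\eqref{drop}, we get
$$\Pr(\rho_{j+1}<\rho_j)\ge\tfrac12\Pr(j\text{ is live})-[\cO:\fa_J]^{b^2}\delta^{2^{-J}}.$$
The sum over $j$ of the left side is at most $b$, while the sum of
$\Pr(j\text{ is live})$ is at least $\frac J2\Pr(\corank\,A\ge2)$.
\end{proof}

\section{Selmer structures}\label{selmer}

Fix a free $\Zp$-module $T$ of rank $d$, with a continuous action of $G_k$ and a
perfect, alternating, equivariant pairing $T\times T\to\Zp(1)$. We suppose that $T$ is
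ramified at only finitely many primes, and de Rham above $p$. Let $M:=T/pT$, and let
$K(M)$ be the extension of $K$ that it cuts out. Note that $\bmu_p\subset K(M)$.
We assume:
\begin{itemize}
\item[(H1)] $M$ is absolutely irreducible over $K$, and $H^1(K(M)/K,M)=0$;
\item[(H2)] some $\tau\in G_k-G_K$ inverts $\bmu_p$ and satisfies $\tau^2=1$ on $M$;
\item[(H3)] some $\sigma\in G_{K(\bmu_p)}$ fixes no nonzero vector of $M$.
\end{itemize}
Put $M^+:=M$ and $M^-:=M\otimes\eta$.

\begin{defn}\label{primes}
Let $q\nmid p$ be a prime of $k$, unramified in $K$ and in $T$. Its \emph{level} is
$e(q):=\ord_p(\N q-\eta(q))$. We call $q$ \emph{silent} if it splits in $K$ and its
Frobenius fixes no nonzero vector of $M$.

Suppose $e$ is large. Raising $\tau$ and $\sigma$ to a large power of $p$, and then
multiplying by an element of $G_{K(M)}$, we can arrange that they act on
$\bmu_{p^{e+1}}$ as $-(1+p^e)$ and $1+p^e$. Fix one such large integer $n_0$, and this
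choice of $\tau$ and $\sigma$ for $e=n_0$. Let $L:=K(M,\bmu_{p^{n_0+1}})$. A
\emph{Kolyvagin prime} is a prime whose Frobenius in $\Gal(L/k)$ is conjugate to
$\tau$. It is inert in $K$ and has level $n_0$.
\end{defn}

Since $G_K$ acts trivially on $\Gal(L/K(M))$, hypothesis (H1) and the
inflation-restriction sequence give
\begin{equation}\label{h1}
H^1(L/k,M^\pm)=0.
\end{equation}
Fix a finite set $S$ of places of $k$, containing the infinite places, those above
$p$, and those ramified in $K$ or $T$. We take $S$ so large that for each of the
modules $M^\pm$ and $\bmu_{p^j}\otimes\eta$ ($j\le n_0$), a class in $H^1$ that is
unramified outside $S$ and locally trivial on $S$ is zero. This is possible
because classes that are locally trivial everywhere vanish, by \eqref{h1} in the
first case and because the Galois action is cyclic in the second.

If $\Gamma$ is a $p$-primary abelian group, then $H^1(k,\Gamma\otimes\eta)$ is the group of
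homomorphisms $G_K\to\Gamma$ on which $c$ acts as $-1$. We call these \emph{dihedral}.
For $q\notin S$ we have $H^1_s(k_q,\Gamma\otimes\eta)\cong\Gamma[p^{e(q)}]$. If $q$ is inert, then
$H^1_\ur(k_q,\Gamma\otimes\eta)=0$, so a dihedral homomorphism unramified at $q$ is
locally trivial there.

Suppose $\chi:G_K\to\bmu_{p^\infty}(\bar\Q_p)$ is a dihedral character of finite order.
Let $\cO:=\Zp[\chi]$, $T_\chi:=T\otimes\cO(\chi)$, $V_\chi:=T_\chi[1/p]$, $W_\chi:=V_\chi/T_\chi$, and
$$r(\chi):=\dim_{\cO[1/p]}H^1_f(K,V_\chi),$$
with $H^1_f$ as in \cite{BK}. We have $T_\chi/\varpi\cong M\cong W_\chi[\varpi]$.

For a place $u$ of $k$ put
$$\cH_u:=\bigoplus_{v\mid u}H^1(K_v,M)=H^1(k_u,M^+)\oplus H^1(k_u,M^-).$$
The Tate pairing on $\cH_u$ is perfect and symmetric, and the two summands on the
right are the eigenspaces of $c$, which are orthogonal. Let $\cF_\chi(u)\subset\cH_u$ be
the image of $\oplus_v H^1_f(K_v,T_\chi)$. It is also the inverse image of
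$\oplus_v H^1_f(K_v,W_\chi)$ (\cite{R} Lemma 1.3.8). These conditions define a Selmer group
$$\Sel_\chi=\Sel_\chi^+\oplus\Sel_\chi^-\subset H^1(K,M),$$
which decomposes as shown because of part (i) of the next lemma. Since
$M^{G_K}=0$, we have $r(\chi)\le\dim\Sel_\chi$.

\begin{lem}\label{local}
\begin{enumerate}
\item $\cF_\chi(u)$ is Lagrangian and stable under $c$. It depends only on the
restriction of $\chi$ to the decomposition groups above $u$.
\item If $q\notin S$ and $\chi$ is unramified at $q$, then $\cF_\chi(q)$ is the
unramified subspace $\cH_q^\ur$.
\item If $q$ is silent, then $M$ has no cohomology over any Galois $p$-extension
of $k_q$.
\item If $q$ is a Kolyvagin prime and $\chi$ is ramified at $q$, then $\cF_\chi(q)$ is a
complement $\cH_q^\tr$ to $\cH_q^\ur$ that is independent of $\chi$. Both eigenspaces of
$c$ on $\cH_q^\ur$ are nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
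For elliptic curves the self-duality in (i) is Proposition 4.4 of \cite{MR1}. In
general, Proposition 3.8 of \cite{BK} gives $\cF_\chi(u)^\perp=\cF_{\chi^{-1}}(u)$, and
transport of structure gives $c\,\cF_\chi(u)=\cF_{\chi^{-1}}(u)$. The automorphism of $\cO$
that inverts the values of $\chi$ is trivial on the residue field, so
$\cF_{\chi^{-1}}(u)=\cF_\chi(u)$. Enlarging $\cO$ does not change $\cF_\chi(u)$. This proves (i).

Assertion (ii) is standard (\cite{R} \S1.3). In (iii), $H^0$ vanishes, and therefore
so do $H^2$ and $H^1$, by duality and the Euler characteristic formula.

For (iv) let $v$ be the prime above $q$, and take $\cO$ to be generated by
$\chi(G_{K_v})$. Every unramified power of $\chi$ is trivial at $v$, so $\chi$ is totally
ramified there. Hence $H^1_f(K_v,W_\chi)=0$ and $H^0(K_v,W_\chi)=M$. So $\cF_\chi(q)$ is the
image of the connecting map $M\to H^1(K_v,M)=\Hom(G_{K_v},M)$. Since $G_{K_v}$ acts
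trivially on $T/pT$ and $\varpi^2\mid p$, this map sends $m$ to
$g\mapsto\varpi^{-1}(\chi(g)-1)m$. The homomorphism $\varpi^{-1}(\chi-1)\bmod\varpi$ is ramified,
and spans the line $H^1(k_q,\Fp\otimes\eta)$. Finally, $\tau$ has both eigenvalues
$\pm1$ on $M$, because it multiplies the pairing by $-1$.
\end{proof}

Let $M'$ be $M^+$ or $M^-$. A \emph{self-dual Selmer structure} on $M'$ is a choice of
Lagrangians $\cF(u)\subset H^1(k_u,M')$, almost all of them unramified. We write
$\Sel_\cF$ for its Selmer group.

\begin{lem}\label{step}
Suppose $\cF$ and $\cF'$ are self-dual Selmer structures on $M'$ that agree away from
$q\notin S$, and $\cF(q)$ is unramified. Then $\dim\Sel_{\cF'}\le\dim\Sel_\cF+d$. If the
localization $\Sel_\cF\to\cF(q)$ is surjective, then
$$\dim\Sel_{\cF'}=\dim\Sel_\cF-\dim\cF(q)/(\cF(q)\cap\cF'(q)).$$
\end{lem}

\begin{proof}
The first claim holds because $\dim\cF'(q)\le d$. By Poitou--Tate duality, the
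Selmer group with no condition at $q$ has Lagrangian image in $H^1(k_q,M')$. If this
image contains $\cF(q)$, then it equals $\cF(q)$, so that Selmer group is $\Sel_\cF$.
The formula follows.
\end{proof}

\section{Boxes and twin primes}\label{boxes}

Let $X$ be large and $\ell:=\log\log X$. Fix a small constant $\alpha>0$. Implied
constants may depend on $\alpha$ and on the data of \S\ref{selmer}, and $o(1)$ refers
to $X\to\infty$.

\begin{defn}\label{boxdef}
Divide $(\exp(\ell^{10}),\infty)$ into consecutive intervals $(P,P+P/\log X]$. A
\emph{slot} of size $P\le X$ is the set $\cP$ of primes of $k$ that have norm in one such
interval and a given Frobenius class in $\Gal(L/k)$. The Chebotarev theorem, with
its classical error term, gives $|\cP|\gg P/(\log X)^2$. A slot is \emph{high} if
$\log P\ge(\log X)^{2/3}$.

A \emph{box} is a set of ideals $\{\fc_0q_1\cdots q_m:q_i\in\cP_i\}$, where the $\cP_i$ are
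distinct slots, of sizes $P_i$, and the prime factors of $\fc_0$ have norm at most
$\exp(\ell^{10})$. The box is \emph{typical} if
\begin{itemize}
\item its ideals have at most $\ell/\alpha$ distinct prime factors;
\item at most $\sqrt\ell$ of these divide $\fc_0$ or lie in slots with $\log P_i<\ell^{30}$;
\item it has at least $\alpha\ell$ high slots of Kolyvagin primes, and at least
$\alpha\ell$ high slots of silent primes of level $n_0$.
\end{itemize}
\end{defn}

All boxes in \S\S\ref{boxes}--\ref{main} are typical, and all estimates are uniform
in the box.

For a finite set $\Sigma\supset S$, let $\Omega_\Sigma$ be the maximal abelian extension of $L$ of
exponent $p^{n_0}$ that is unramified outside $\Sigma$. It is Galois over $k$, of degree
$e^{O(|\Sigma|)}$. Let $\cP$ be a slot disjoint from $\Sigma$. We say that $\Sigma$ is
\emph{regular for $\cP$} if each conjugacy class of $\Gal(\Omega_\Sigma/k)$ above the class of
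$\cP$ occurs as a Frobenius class in $\cP$ with between $0.9$ and $1.1$ times its
expected frequency. This property passes to subsets of $\Sigma$ containing $S$. An ideal
$\fc$ of a box is \emph{regular} if, whenever $\log P_i\ge\ell^{30}$, the set consisting of
$S$ and the prime factors of $\fc/q_i$ is regular for $\cP_i$.

The next two propositions are proved in Appendix \ref{appa}.

\begin{prop}\label{sieve}
Fix $n$. Suppose that $[k':\Q]\le n$, that $\exp(\ell^{10})\le P\le X$ and $2\le Y\le X^n$, and
that $|z_\fq|\le1$ for each prime $\fq$ of $k'$. The number of primitive Hecke characters
$\theta$ of $k'$ of finite order, with conductor $\ff$ satisfying
$|\mathrm{disc}\,k'|\,\N\ff\le Y$, such that
$$\Bigl|\sum_{\N\fq\le2P}z_\fq\theta(\fq)\Bigr|\ge Pe^{-\ell^2},$$
is at most $\exp(O_n(\ell^2(1+\log Y/\log P)))$.
\end{prop}

\begin{prop}\label{regular}
The proportion of ideals in a box that are not regular is $o(1)$.
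\end{prop}

We treat two families at once. Each consists of a group $\Gamma$, a character $\lambda$ of
$\Gamma$, and finite sets $\cX(\fc)$ of dihedral homomorphisms $\phi:G_K\to\Gamma$.
\begin{itemize}
\item[(I)] $\Gamma$ is finite and killed by $p^{n_0}$, and $\lambda\ne1$. The ideal $\fc$ is
squarefree and prime to $S$, and $\cX(\fc)$ consists of the $\phi$ whose ramified primes
outside $S$ are exactly the factors of $\fc$.
\item[(II)] $\Gamma=\Qp/\Zp$, $\lambda$ is injective, and $\cX(\fc)=\Hom(\Gal(K[\fc]/K),\Gamma)$.
\end{itemize}
We choose $\fc$ uniformly in a box on which $\cX(\fc)$ is nonempty, then choose $\phi$
uniformly in $\cX(\fc)$, and put $\chi:=\lambda\circ\phi$.

\begin{defn}
A slot of the box is \emph{movable} if it is high and consists of Kolyvagin primes
or of silent primes. Let $\Sigma_0$ consist of $S$ and the prime factors of $\fc$ that are
not in movable slots. Put $U_e:=H^1(k_{\Sigma_0}/k,\bmu_{p^e}\otimes\eta)$. Two primes $q$ of a
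movable slot are \emph{twins} if they have the same level $e$, and their localization
maps
$$U_e\to H^1_\ur(k_q,\bmu_{p^e}\otimes\eta)\cong\Z/p^e\Z$$
have the same kernel.
\end{defn}

\begin{lem}\label{twins}
Let $\cT$ be a class of twins of level $e$, and $q^*\in\cT$. There are generators $s_q$
of $H^1_s(k_q,\Z/p^e\Z\otimes\eta)$, for $q\in\cT$, with the following property. For each
$q\ne q^*$ there is a dihedral $u_q:G_K\to\Z/p^e\Z$ that is locally trivial on $\Sigma_0$,
has singular parts $s_q$ at $q$ and $-s_{q^*}$ at $q^*$, and is unramified elsewhere.
\end{lem}

\begin{proof}
Two homomorphisms to $\Z/p^e\Z$ with the same kernel differ by a unit. So we can
choose the $s_q$ so that local duality with $s_q$ gives the same functional on $U_e$
for every $q$. By Poitou--Tate duality, this is the condition for $u_q$ to exist.
\end{proof}

Put $u_{q^*}:=0$. Now fix $\Sigma_0$, and for each movable slot fix a twin class $\cT_i$, of
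level $e_i$, and a prime $q_i^*\in\cT_i$. Let $\fc^*$ be the resulting ideal. If
$\phi^*\in\cX(\fc^*)$, write its singular part at $q_i^*$ as $s_{q_i^*}\otimes\gamma_i$ with
$\gamma_i\in\Gamma[p^{e_i}]$. For every choice of $q_i\in\cT_i$, the map
$$\phi^*\longmapsto\phi^*+\sum_iu_{q_i}\otimes\gamma_i$$
is a bijection $\cX(\fc^*)\to\cX(\fc)$, in either family.

Fixing $\Sigma_0$, the $\cT_i$ and $\phi^*$ therefore divides our probability space into
pieces, which we call \emph{cells}. In a cell the $q_i\in\cT_i$ are independent and
uniform, and
\begin{equation}\label{cell}
\chi=\chi^*\prod_i\zeta_i^{u_{q_i}},\qquad \chi^*:=\lambda\circ\phi^*,\quad\zeta_i:=\lambda(\gamma_i).
\end{equation}
The image under $\chi$ of inertia at $q_i$ is generated by $\zeta_i$. It follows that the
order of $\chi$ is constant on the cell, as are its restrictions to the
decomposition groups above $\Sigma_0$.

\begin{defn}\label{ample}
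A cell is \emph{$(J,n)$-ample} if
\begin{itemize}
\item[(a)] $\zeta_i\ne1$ for at least half of the movable Kolyvagin slots, and
\item[(b)] there are $J$ movable silent slots with $|\cT_i|\ge\ell$, $\zeta_i\neq1$, and
$\ord(\zeta_i)\ge p^{-n}\ord(\chi)$.
\end{itemize}
\end{defn}

The condition $|\cT_i|\ge\ell$ is harmless. Since $|U_e|=\exp(O(e\ell))$, a slot contains
only $\exp(O(\ell^2))$ twin classes of level at most $\ell$. Hence
\begin{equation}\label{small}
\Pr(\text{some movable slot has $e_i\le\ell$ and $|\cT_i|<\ell$})=o(1).
\end{equation}

\section{Variation of the residual Selmer group}\label{var}

\begin{lem}\label{cheb}
Suppose $\Sigma$ is regular for a slot $\cP$. Let $q$ be uniformly distributed either in
$\cP$, or (if $\cP$ is a movable Kolyvagin slot and $\Sigma\supset\Sigma_0$) in a twin class of
$\cP$. Let $Y\subset H^1(k_\Sigma/k,M')$ have dimension $s$.
\begin{enumerate}
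\item The map $Y\to H^1_\ur(k_q,M')$ fails to be surjective with probability at most
$2p^{d-s}$.
\item If $\cP$ is a Kolyvagin slot, a given nonzero $y\in Y$ is locally trivial at $q$
with probability at most $1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A:=\Gal(\Omega_\Sigma/L)$. The image of the evaluation map $A\to\Hom(Y,M')$ is a
$G_k$-submodule. By \eqref{h1} no nonzero element of $Y$ vanishes on $A$, and $M'$ is
absolutely irreducible, so this map is surjective.

In the first case let $A_0:=A$. In the second let $A_0$ be the subgroup of $A$ on
which all classes of $U_{n_0}$ vanish, so that the twin class of $q$ depends only on its
Frobenius modulo $A_0$. The composition factors of $A/A_0$ have dimension one, and
$d\ge2$, so $A_0\to\Hom(Y,M')$ is still surjective.

If Frobenius were uniformly distributed in a coset $gA_0$, the localization map
$Y\to M'/(g-1)M'$ would thus be a uniformly random linear map. The two probabilities
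would then be at most $p^{d-s}$ and $1/p$. By regularity, the true probabilities are
larger by a factor of at most $11/9$.
\end{proof}

At a split prime, $\cF_\chi$ depends on the value of $\chi$ at Frobenius, and hence on
all the other primes. We avoid this dependence by first proving a crude bound that
holds for all local conditions at once.

\begin{defn}
An ideal $\fc$ of a box is \emph{good} if it is regular, and $\dim\Sel_\cF\le\ell^{3/4}$ for
every self-dual Selmer structure $\cF$ on $M^+$ or $M^-$ that is unramified outside $S$
and $\fc$.
\end{defn}

\begin{prop}\label{good}
The proportion of ideals in a box that are not good is $o(1)$.
\end{prop}

\begin{proof}
The number of Lagrangians in $H^1(k_u,M')$ is bounded independently of $u$. Label
them, with repetitions, by a fixed finite set. Choose a label for each place in $S$,
each prime dividing $\fc_0$, and each slot. There are $e^{O(\ell)}$ choices.

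Order the slots by size. Let $s_i$ be the dimension of the Selmer group with the
labelled conditions at $S,\fc_0,q_1,\dots,q_i$ and unramified conditions elsewhere. Call
$i$ a \emph{rise} if $s_i>s_{i-1}\ge\frac12\ell^{3/4}$ and the set of places used before
step $i$ is regular for $\cP_i$. By Lemmas \ref{step} and \ref{cheb}, the conditional
probability of a rise at $i$, given $q_1,\dots,q_{i-1}$, is at most $p^{-\ell^{3/4}/3}$.

Each step increases $s_i$ by at most $d$, and $s_i=O(\sqrt\ell)$ until we reach the slots
with $\log P_i\ge\ell^{30}$. So if $\fc$ is regular and the final dimension exceeds
$\ell^{3/4}$, there are at least $\ell^{3/4}/(3d)$ rises. Summing over their positions and
over the labels, this has probability at most $e^{O(\ell)}p^{-\ell^{3/2}/(9d)}=o(1)$. Now apply
Proposition \ref{regular}.
\end{proof}

Fix a cell satisfying Definition \ref{ample}(a). Let $\cQ$ be the set of indices of the
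movable Kolyvagin slots with $\zeta_i\ne1$, so $|\cQ|\ge\alpha\ell/2$. For $B\subset\cQ$, let
$\Sel_B=\Sel_B^+\oplus\Sel_B^-$ be obtained from $\Sel_\chi$ by imposing the unramified
condition, in place of the transverse one, at $q_i$ for $i\in B$. By Lemma \ref{local},
$\Sel_B$ depends only on the $q_i$ with $i\in\cQ-B$.

\begin{prop}\label{tight}
There is a constant $C$ such that in such a cell, if $|B|\le|\cQ|/2$, then:
\begin{enumerate}
\item $\E[1_{\fc\text{ good}}\,2^{\dim\Sel_B^\pm}]\le C$;
\item for every $s$, the probability that $\fc$ is good and some nonzero class of
$\Sel_\chi$ is unramified at all $q_i$ with $i\in B$ is at most $2C2^{-s}+2p^s2^{-|B|}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may suppose that the cell contains a good ideal. Then $\Sel_\cQ^\pm$, which is
constant on the cell, has dimension $s_0\le\ell^{3/4}$. Choose the primes indexed by
$\cQ-B$ one at a time, making each condition transverse, and let $s_j$ be the dimension
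after $j$ steps. Let $Z_j:=2^{s_j}$ if at each of the first $j$ steps the union of
$\Sigma_0$ with the primes already chosen was regular for the next slot. Otherwise let
$Z_j:=0$.

By Lemmas \ref{local}(iv) and \ref{step}, the dimension drops whenever localization
at the new prime is surjective. So Lemma \ref{cheb}(i) gives
$$\E Z_j\le\E\bigl[Z_{j-1}(\tfrac12+2^{d+1}p^{d-s_{j-1}})\bigr]\le\tfrac12\E Z_{j-1}+2(2p)^d.$$
There are at least $\alpha\ell/4>s_0$ steps, and (i) follows.

A class of $\Sel_\chi$ that is unramified at $q_i$ is locally trivial there, since it is
also transverse. So the event in (ii) gives a nonzero element of $\Sel_B^+$ or
$\Sel_B^-$ that is trivial at all $q_i$ with $i\in B$. By (i) we may assume that both
groups have dimension at most $s$, at a cost of $2C2^{-s}$. Choose the primes indexed
by $B$ last, and apply Lemma \ref{cheb}(ii) to each nonzero element.
\end{proof}

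\section{The Selmer matrix}\label{matrix}

Fix a $(J,n)$-ample cell containing a regular ideal, and a subset $Q\subset\cQ$. Number
the silent slots of Definition \ref{ample}(b) by $j=1,\dots,J$, and choose distinct
primes $q_{j,1},\dots,q_{j,N}\in\cT_j$. Fix the primes in all remaining slots outside
$Q$. In this section only the primes $q_i$ with $i\in Q$ vary, and $J$, $N$ and $|Q|$ are
bounded.

Let $h_{j,a}:=u_{q_{j,a}}-u_{q_{j,1}}$, reduced modulo the order of $\zeta_j$. Let
$\tilde F/K$ be the extension cut out by all the $h_{j,a}$, and $\tilde G$ its Galois group.
We use the notation of \S\ref{rings}, and let $F$ be the subfield with group $G$. If
$\chi$ is the character of the cell with primes $q_{j,1}$, then by \eqref{cell} the
character with primes $q_{j,a_j}$ is $\chi\psi_\ba$.

For $a\ge2$, the homomorphism $h_{j,a}$ is totally ramified at $q_{j,a}$, where all the
others are unramified. So these homomorphisms are linearly independent modulo $p$,
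and $F\cap K(M)=K$. In particular $M$ is absolutely irreducible over $F$. We write $c$
also for the restriction of $\tau$ to $F$.

Let $\Sigma$ consist of $\Sigma_0$ and the movable Kolyvagin primes of $\fc$ not indexed by $Q$.
The extension $\tilde F/K$ splits completely above $\Sigma$ and above every Kolyvagin
prime, and ramifies only at silent primes. Put
$$\cH:=\bigoplus_{u\in\Sigma}\cH_u,\qquad\cF:=\bigoplus_{u\in\Sigma}\cF_\chi(u).$$
By the choice of $S$ and Poitou--Tate duality, $H^1(k_\Sigma/K,M)$ maps isomorphically
onto a Lagrangian $\cG\subset\cH$, and $\cF\cap\cG=\Sel_Q$.

Choose a $c$-stable Lagrangian $\cC\subset\cH$ such that
\begin{equation}\label{comp}
\cH=\cG\oplus\cC,\qquad\cF=(\cF\cap\cG)\oplus(\cF\cap\cC).
\end{equation}
To find one, work in each eigenspace of $c$. Take a complement $\cF_1$ to $\cF\cap\cG$ in
$\cF$, and pull back a Lagrangian complement to the image of $\cG\cap\cF_1^\perp$ in
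$\cF_1^\perp/\cF_1$.

Since $|G|$ is odd, we can choose one place of $F$ above each place of $K$ over $\Sigma$ so
that the chosen set is stable under $c$. This identifies
$\oplus_{w\mid\Sigma}H^1(F_w,M)$ with $\cH\otimes\Lambda$, and $\cC\otimes\Lambda$ is a Lagrangian stable
under $\Gal(F/k)$. None of these choices depends on the $q_i$ with $i\in Q$. For
$q\notin\Sigma$ let $\cS_q:=\oplus_{w\mid q}H^1_s(F_w,M)$.

\begin{lem}\label{section}
Localization is an isomorphism
$$H^1(F,M)\longrightarrow\bigl((\cH/\cC)\otimes\Lambda\bigr)\oplus\bigoplus_{q\notin\Sigma}\cS_q.$$
\end{lem}

\begin{proof}
A $G$-invariant element of the kernel comes from $H^1(K,M)$. It is unramified outside
$\Sigma$, because the primes that ramify in $F/K$ are silent. So it lies in
$\cG\cap\cC=0$. As $G$ is a $p$-group, the kernel is zero.

Let $\Sigma'\supset\Sigma$ be finite and contain the primes ramified in $F$. In
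$\oplus_{w\mid\Sigma'}H^1(F_w,M)$, the image of $H^1(k_{\Sigma'}/F,M)$ is Lagrangian. So is the
sum of $\cC\otimes\Lambda$ and the unramified subspaces above $\Sigma'-\Sigma$. We have just
seen that these meet trivially, so they are complementary. This gives surjectivity.
\end{proof}

Let $\kappa_q:\cS_q\to H^1(F,M)$ be the restriction of the inverse isomorphism. For
distinct $q,q'\notin\Sigma$, and $\xi\in\cS_q$, $\xi'\in\cS_{q'}$, use the Tate pairing above $q'$ to
define the symbol
$$[\xi,\xi']_{q,q'}:=\langle\kappa_q(\xi),\xi'\rangle_{q'}.$$
(Compare the ramification sections and symbols of \cite{Sm1} \S3.) The symbol is
invariant under $\Gal(F/k)$. Since $\cC\otimes\Lambda$ is isotropic, global reciprocity for
$\kappa_q(\xi)\cup\kappa_{q'}(\xi')$ gives
\begin{equation}\label{recip}
[\xi,\xi']_{q,q'}=-[\xi',\xi]_{q',q}.
\end{equation}

Let $F_1:=F\,K(M)$. Since $\tau$ inverts $\Gal(F_1/K(M))\cong G$, all lifts of $\tau|_{K(M)}$ to
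$F_1$ are conjugate, and they have order two. For each Kolyvagin prime $q\notin\Sigma$, fix a
prime of $F_1$ above it with Frobenius $\tau$. This identifies $\cS_q$ with
$$M_0\otimes\Lambda,\qquad M_0:=\Hom(\bmu_p,M),$$
where $c$ acts as $\tau$ on $M_0$ and by inversion on $G$. We view $M_0$ as $M_0\otimes1$.

\begin{defn}
Put
$$\cV:=(\cF+\cC)/\cC\oplus M_0^Q,\qquad\cV':=((\cF+\cC)/\cF)^*\oplus M_0^Q.$$
By \eqref{comp}, both spaces have dimension $b:=\dim\Sel_Q+d|Q|$. Fix bases for them.
We denote the components of a vector $y$ by $y_0$ and $y_i$ ($i\in Q$).

Lemma \ref{section} identifies $\cV\otimes\Lambda$ with the module of classes in $H^1(F,M)$ that
lie in $(\cF+\cC)\otimes\Lambda$ above $\Sigma$ and are unramified outside $\Sigma$ and the $q_i$. For
$x\in\cV'$ and $g\in G$, define a functional $x\otimes g$ on this module as follows: apply
$x_0$ to the $g$-component above $\Sigma$, and for each $i\in Q$ add the Tate pairing with the
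transverse class above $q_i$ whose singular part is $gx_i$. Define $\bar\Phi\in M_b(\Lambda)$ by
$$x^\tp\bar\Phi y:=\sum_{g\in G}(x\otimes g)(y\otimes1)\cdot g.$$
\end{defn}

The kernel of $\bar\Phi$ on $\cV\otimes\Lambda$ is the Selmer group over $F$ with conditions
$\cF\otimes\Lambda$ above $\Sigma$, transverse conditions at the $q_i$, and unramified conditions
elsewhere. Passing to $G$-invariants identifies $\cV$ with a subspace of $H^1(K,M)$, and
gives $\ker\Phi_0=\Sel_\chi$. Under this identification $y_i$ is the singular part of $y$ at
$q_i$.

\begin{prop}\label{present}
Let $\cO=\Zp[\chi]$. There is a lift $\Phi\in M_b(\cO[\tilde G])$ of $\bar\Phi$ such that
$r(\chi\psi)\le\corank\,\psi^{-1}(\Phi)$ for every character $\psi$ of $\tilde G$.
\end{prop}

\begin{proof}
Let $R:=\cO[\tilde G]$, and let $D$ be the Pontrjagin dual of $H^1_f(\tilde F,W_\chi)$, with $R$
acting by precomposition. Since $M^{G_{\tilde F}}=0$, the dual of $D\otimes_R\Lambda$ is the group
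of classes in $H^1(F,M)$ whose image lies in $H^1_f(\tilde F,W_\chi)$. Above $\Sigma$ and the
$q_i$, the extension $\tilde F/K$ splits completely, so the local conditions there are
those of $\cF_\chi$. Every other prime is silent, or is unramified for both $\chi$ and
$\tilde F$. By Lemma \ref{local}, this group is the kernel of $\bar\Phi$.

Thus $D\otimes_R\Lambda$ is the cokernel of $\bar\Phi^\tp$. By Nakayama's lemma its $b$ generators
lift to generators of $D$, and by right exactness each of its $b$ relations lifts to a
relation in $D$. So $D$ is a quotient of the cokernel of $\Phi^\tp$ for some lift $\Phi$.
Finally, $r(\chi\psi)$ is the rank of $D\otimes_{R,\psi^{-1}}\cO$.
\end{proof}

For $x\in\cV'$, $y\in\cV$ and distinct $i,i'\in Q$, put
$$\Theta_{ii'}(x,y):=y_i\otimes x_{i'}-cx_i\otimes cy_{i'}\in M_0\otimes M_0.$$

\begin{prop}\label{equi}
Fix $x$, $y$ and $j\le J$. Suppose that some $\Theta_{ii'}(x,y)$ has a nonzero component in the
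$(-1)^j$-eigenspace of $c\otimes c$. Then the average of $\bias_j(x^\tp\bar\Phi y)$ over the primes
indexed by $Q$ is at most $J/N+o(1)$.
\end{prop}

\begin{proof}
Outside an event of probability $J/N$, the vectors $\ba$ and $\ba'$ differ in every
coordinate. Fix such a pair. Then $\Pi:=\Pi_j$ is a product of $j$ independent linear
forms on $G$. So $\Pi$ is not identically zero, and $\Pi(g^{-1})=\varepsilon\Pi(g)$ with
$\varepsilon:=(-1)^j$.

Fix all primes except $q:=q_i$ and $q':=q_{i'}$, and write $x^\tp\bar\Phi y=\sum f_gg$. Every term
in the definition of $f_g$ is independent of $q$ or of $q'$, except for
$$[y_i,gx_{i'}]_{q,q'}+[y_{i'},gx_i]_{q',q}.$$
Define a linear form $\beta$ on $M_0\otimes M_0$ by
$\beta(u\otimes v):=\sum_g\Pi(g)[u,gv]_{q,q'}$. Invariance of the symbol gives
$\beta\circ(c\otimes c)=\varepsilon\beta$. By \eqref{recip}, the two displayed terms contribute to
$\sum_gf_g\Pi(g)$ the amount
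$$\beta(y_i\otimes x_{i'})-\varepsilon\beta(x_i\otimes y_{i'})=\beta(\Theta_{ii'}(x,y))=\beta(\Theta),$$
where $\Theta\ne0$ is the $\varepsilon$-component of $\Theta_{ii'}(x,y)$. So it suffices to show that
\begin{equation}\label{bilinear}
\E_q\,\bigl|\E_{q'}\,z_{q'}\,\e(\beta(\Theta))\bigr|=o(1)
\end{equation}
uniformly for coefficients $|z_{q'}|\le1$.

Write $\Theta=\sum_mu_m\otimes v_m$, where the $v_m$ form a basis of $M_0$, and put
$\xi_m:=\sum_g\Pi(g)g^{-1}u_m\in M_0\otimes\Lambda$. The tensor $\sum\xi_m\otimes v_m$ is nonzero and is fixed by
$c\otimes c$, and $\beta(\Theta)=\sum_m[\xi_m,v_m]_{q,q'}$. Let $(\;,\;):M\times M_0\to\Fp$ be the invariant
pairing induced by the pairing on $T$, and define a homomorphism
$$\theta_q:G_{F_1}\to\Fp,\qquad\theta_q(s):=\sum_m(\kappa_q(\xi_m)(s),v_m).$$
Since $\kappa_q$ is equivariant, $\theta_q$ is invariant under conjugation by $\tau$. As $p$ is odd, it
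extends uniquely to a homomorphism on $G_{F'}$, where $F'$ is the fixed field of $\tau$ in $F_1$.

Let $\fq'$ be the prime of $F'$ below our chosen prime above $q'$. It has norm $\N q'$ and is
inert in $F_1$. Up to a universal sign, the Tate pairing of an unramified class with
$v_m$ is the pairing of its value at Frobenius with $v_m$. Hence
$$\beta(\Theta)=\pm2\,\theta_q(\mathrm{Frob}_{\fq'}).$$

We claim that $\theta_q$ is ramified above $q$. Let $I\subset G_{F_1}$ be the closed subgroup
generated by the inertia groups above $q$. It is normal in $G_F$. If $\theta_q(I)=0$, then
$$\sum_m(\gamma\,\kappa_q(\xi_m)(s),v_m)=0\qquad(s\in I,\ \gamma\in G_F).$$
The image of $G_F$ spans $\mathrm{End}(M)$ and the $v_m$ are independent, so every
$\kappa_q(\xi_m)$ vanishes on $I$. Then every $\xi_m$ is zero, a contradiction.

On the other hand $\theta_q$ is unramified outside $\Sigma$, $q$ and the $q_{j,a}$. Therefore the
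Hecke characters $\e(\pm2\theta_q)$ of $F'$ are distinct for distinct $q$. The field $F'$ does not
depend on $q$ or $q'$ and has bounded degree. Its discriminant and the conductors of
these characters have norm $X^{O(1)}$.

The slots are high, so by Proposition \ref{sieve} the sum over $q'$ in \eqref{bilinear}
is less than $P_{i'}e^{-\ell^2}$ for all but $\exp(\sqrt{\log X})$ primes $q$. Since $\Sigma_0$ is regular
for both slots, $|\cT_i|\ge P_ie^{-O(\ell)}$ and $|\cT_{i'}|\ge P_{i'}e^{-O(\ell)}$. This proves
\eqref{bilinear}.
\end{proof}

\begin{lem}\label{plane}
Suppose that every nonzero class in $\Sel_\chi$ is ramified at two or more of the $q_i$ with
$i\in Q$. If $x\ne0$, $x^\tp\Phi_0=0$, and $Y\subset\ker\Phi_0$ is a plane, then $\Theta_{ii'}(x,y)\ne0$ for
some $y\in Y$ and some $i\ne i'$.
\end{lem}

\begin{proof}
Suppose first that $x_i=0$ for all $i\in Q$. By \eqref{comp}, the functional $x_0$ is given by
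pairing with a class $z\in\Sel_Q$. For each $y\in\cV\subset H^1(K,M)$, reciprocity gives
$$0=x^\tp\Phi_0y=\sum_{u\in\Sigma}\langle z,y\rangle_u=-\sum_{i\in Q}\langle z,y_i\rangle_{q_i}.$$
So $z$ is locally trivial at every $q_i$. It then lies in $\Sel_\chi$, and is zero by
hypothesis. This contradicts $x\ne0$.

Hence $x_i\ne0$ for some $i\in Q$. Choose a linear form $\mu$ on $M_0$ with $\mu(cx_i)=1$. Since
$\dim Y=2$, there is a nonzero $y\in Y$ with $\mu(y_i)=0$. Choose $i'\ne i$ with $y_{i'}\ne0$.
Then $(\mu\otimes1)\Theta_{ii'}(x,y)=-cy_{i'}\ne0$.
\end{proof}

\section{The main theorems}\label{main}

\begin{prop}\label{celltheorem}
For every $\epsilon>0$ there is a $J$ with the following property. For every $n$, if $X$ is
sufficiently large, then in every $(J,n)$-ample cell
$$\Pr(\fc\text{ is good and }r(\chi)\ge2)\le\epsilon.$$
\end{prop}

\begin{proof}
We may suppose that the cell contains a good ideal. Let $Q\subset\cQ$ be the union of two
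disjoint sets of size $t$. Let $\mathcal E$ be the event that $\dim\Sel_Q\le2s$ and the
hypothesis of Lemma \ref{plane} holds. It depends only on the Kolyvagin primes. Apply
Proposition \ref{tight}(i) to $Q$, and (ii) to its two halves. This shows that we can
choose $s$ and then $t$, depending only on $\epsilon$, so that the probability that $\fc$ is
good and $\mathcal E$ fails is at most $\epsilon/4$.

On $\mathcal E$ we have $b\le b_0:=2s+2td$. Choose an even $J\ge16b_0/\epsilon$. In a $(J,n)$-ample
cell $[\cO:\fa_J]\le p^{Jp^n}$. So we can choose $\delta$, depending only on $\epsilon$ and $n$, for which
the bound of Proposition \ref{lift} is at most $\epsilon/2$.

Choose the prime in each of the $J$ silent slots in two stages: first an ordered list
of $N$ distinct primes of $\cT_j$, and then an index $a_j$. This gives the uniform
distribution on $\cT_j$, and puts us in the setting of \S\ref{matrix}. By Proposition
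\ref{equi}, Markov's inequality and Lemma \ref{plane}, the probability that $\mathcal E$
holds and $\Phi$ is not $\delta$-generic is at most
$$p^{2b_0}J\,(J/N+o(1))/\delta.$$
This is less than $\epsilon/4$ if $N$, and then $X$, is large. When $\mathcal E$ holds and $\Phi$ is
$\delta$-generic, Propositions \ref{present} and \ref{lift} (the latter with $\zeta_j^{-1}$ in place
of $\zeta_j$) give $\Pr_\ba(r(\chi\psi_\ba)\ge2)\le\epsilon/2$.
\end{proof}

\begin{thm}\label{mainI}
Suppose $T$ satisfies {\rm(H1)--(H3)}. Let $\Gamma$ be a nontrivial finite abelian $p$-group,
and $S_0$ a finite (possibly empty) set of primes of $k$. For $100\%$ of the dihedral
extensions $F/K$ with group $\Gamma$ that are unramified above $S_0$, every nontrivial
character $\chi$ of $\Gal(F/K)$ has $r(\chi)\le1$.
\end{thm}

\begin{proof}
Choose $n_0$ with $p^{n_0}\Gamma=0$, and consider family (I). Enlarge $S$ so that it contains
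$S_0$, and so that every restriction of a dihedral $\phi$ to the decomposition groups above
$S_0$ is attained by an element of $H:=H^1(k_S/k,\Gamma\otimes\eta)$.

By Poitou--Tate duality and the choice of $S$, the singular parts of $\phi$ at the primes
dividing $\fc$ can be prescribed freely. Thus
$$|\cX(\fc)|=|H|\,w(\fc),\qquad w(\fc):=\prod_{q\mid\fc}\bigl(|\Gamma[p^{e(q)}]|-1\bigr),$$
and for random $\phi\in\cX(\fc)$ these singular parts are independent, each uniform among the
nonzero values. The function $w$ is constant on boxes. By Lemma \ref{anatomy}, for a
suitable $\alpha$, disjoint typical boxes carry all but $o(1)$ of the $\phi$ with $\N\fc\le X$.

Fix $\lambda\ne1$. At each prime of $\fc$ of level $n_0$, independently, $\chi=\lambda\circ\phi$ is ramified
with probability at least $2/3$. With \eqref{small}, this shows that for each fixed $J$
the cell is $(J,n_0)$-ample with probability $1-o(1)$. By Propositions \ref{good} and
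\ref{celltheorem}, $r(\chi)\le1$ with probability $1-o(1)$. Letting $\lambda$ vary, we see that
almost all $\phi$ are surjective and satisfy the conclusion.

Each $\cX(\fc)$ is a union of cosets of $H$, so a fixed positive proportion of it is
unramified above $S_0$. The norm by which we order extensions is within a bounded
factor of $\N\fc$. By \eqref{W}, such a change of ordering preserves sets of density zero.
\end{proof}

\begin{thm}\label{mainII}
Suppose $T$ satisfies {\rm(H1)--(H3)}. There is a set of ideals $\fc$ of $k$, of natural
density one, along which
$$\sum_{\chi:\,r(\chi)\ge2}r(\chi)=o([K[\fc]:K]),$$
where $\chi$ runs through the characters of $\Gal(K[\fc]/K)$.
\end{thm}

\begin{proof}
Consider family (II), with $\fc$ uniform among the ideals of norm at most $X$. By Lemma
\ref{anatomy} and Proposition \ref{good}, with probability $1-o(1)$ the ideal $\fc$ is a
good ideal of a typical box. It suffices to prove that
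\begin{equation}\label{goal}
\E\bigl[1_{\fc\text{ good}}\,1_{r(\chi)\ge2}\,r(\chi)\bigr]\to0.
\end{equation}

Suppose $q_1,\dots,q_m\notin S$ divide $\fc$ and have the same level $e\ge1$. By Poitou--Tate
duality, the cokernel of the map $\cX(\fc)\to(\Z/p^e\Z)^m$ given by singular parts is dual
to a subquotient of $H^1(k_S/k,\bmu_{p^e}\otimes\eta)$. By Kummer theory, that group needs
only a bounded number of generators, independently of $e$. So the singular parts
modulo $p$ are uniformly distributed in a subspace of $\Fp^m$ of bounded codimension.
By Hoeffding's inequality,
\begin{equation}\label{half}
\Pr(\chi\text{ has order $p^e$ on inertia at fewer than half of the }q_i)\ll e^{-m/18}.
\end{equation}
In particular, condition (a) of Definition \ref{ample} fails with probability
$O(e^{-\alpha\ell/18})$. Since $r(\chi)\le2\ell^{3/4}$ when $\fc$ is good, those cells contribute $o(1)$ to
\eqref{goal}. On the other cells $\E[1_{\fc\text{ good}}\,r(\chi)^2]$ is bounded, by Proposition
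\ref{tight}(i) with $B$ empty. By the Cauchy--Schwarz inequality, it remains to show that
$\Pr(\fc\text{ good},\ r(\chi)\ge2)\to0$.

Given $\epsilon$, take $J$ from Proposition \ref{celltheorem}. Let $n'$ be a large constant, and
define $e$ by $p^e\le p^{-n'}\ell<p^{e+1}$. By Lemma \ref{levels}, outside an event of
probability $O(p^{-n'})+o(1)$, the order of $\chi$ is at most $p^{n'}\ell$ and $\fc$ has $\gg p^{n'}$
silent prime factors of level $e$ in high slots. By \eqref{half} and \eqref{small}, if $n'$
is large enough then the cell is $(J,2n'+1)$-ample with probability at least
$1-\epsilon-o(1)$. Proposition \ref{celltheorem} now bounds the probability in question by
$2\epsilon+o(1)$.
\end{proof}

\section{Special cases}\label{special}

\subsection{Elliptic curves and abelian varieties}

\begin{lem}
If $E$ satisfies $(*)$, then its $p$-adic Tate module satisfies {\rm(H1)--(H3)}.
\end{lem}

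\begin{proof}
An irreducible subgroup of $\mathrm{GL}_2(\Fp)$ either has order prime to $p$, or contains
$\mathrm{SL}_2(\Fp)$ and hence $-1$. In both cases (H1) holds. The element in $(*)$ has
determinant $-1$, which gives (H2).

If (H3) failed, every element of $G_{K(\bmu_p)}$ would act unipotently. The image of this
group would then be a normal $p$-subgroup of the image of $G_K$, so it would be trivial
by irreducibility. The image of $G_K$ would be cyclic, contrary to absolute
irreducibility.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thma} and \ref{thmb}]
For a dihedral extension $F/K$ we have $r_p(E/F)=\sum_\chi r(\chi)$, and $r(1)=r_p(E/K)$. If
$F/K$ is unramified at $p$ and at the bad primes, then $r(\chi)\equiv\nu\pmod2$ for all $\chi$, by
\cite{MR1} Theorem 7.1. So $r(\chi)\le1$ implies $r(\chi)=\nu$, and the two formulas follow from
Theorems \ref{mainII} and \ref{mainI}. The last assertion of Theorem \ref{thmb} holds
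because $r(\chi)$ bounds the corresponding multiplicity in $E(F)\otimes\bar\Q_p$.
\end{proof}

Now let $A/k$ be an abelian variety of dimension $g$, with a polarization of degree prime
to $p$, and suppose that $G_K\to\mathrm{GSp}_{2g}(\Fp)$ is surjective. Then (H1)--(H3) hold,
with $\sigma$ acting as $-1$. So Theorems \ref{mainI} and \ref{mainII} apply to $A$.

\subsection{Real quadratic fields and cubic fields}
Let $E/\Q$ have conductor $N_E$, and suppose that $G_\Q\to\mathrm{GL}_2(\Fp)$ is surjective.

Let $K$ be real quadratic of discriminant $\Delta$. Suppose that $p>3$, that $p$, $\Delta$ and
$N_E$ are pairwise coprime, and that $\eta(-N_E)=-1$. Then $(*)$ holds, and $\nu=1$ by
\cite{MR1} Proposition 8.2. Theorem \ref{thma} gives
$$r_p(E/K[\fc])\sim[K[\fc]:K]$$
for almost all $\fc$ prime to $pN_E$. In this setting there are no Heegner points and no
dihedral $\Zp$-extensions.

If instead $p=3$, then $(*)$ holds for every quadratic field $K$. A cubic field $K_3$ with
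quadratic resolvent $K$ has $r_p(E/K_3)=r_p(E/\Q)+r(\chi)$, where $\chi$ cuts out the Galois
closure of $K_3$. Its discriminant is, up to a bounded factor, the square of the product
of the primes at which $\chi$ ramifies. So Theorem \ref{mainI} shows that
$$\rank\,E(K_3)\le\rank\,E(\Q)+1$$
for $100\%$ of the cubic fields with resolvent $K$, ordered by discriminant. This is the
proportion that was bounded from below, in another ordering, in \cite{KP}.

\subsection{$\Zp$-extensions}

\begin{cor}\label{vertical}
Suppose that $E$ satisfies $(*)$ and has good ordinary reduction above $p$. Then $100\%$ of
the extensions $F$ of Theorem \ref{mainI} have the following property. For every
nontrivial character $\chi$ of $\Gal(F/K)$ and every $\Zp$-extension $K_\infty/K$, we have
$r(\chi\psi)\le1$ for all but finitely many characters $\psi$ of $\Gal(K_\infty/K)$ of finite order.
\end{cor}

\begin{proof}
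By the proof of Theorem \ref{mainI}, we may suppose that every nontrivial $\chi$ is ramified
away from $p$ and has $r(\chi)\le1$. Then $F\cap K_\infty=K$. The $\chi$-part of the dual of
$\Sel_{p^\infty}(E/FK_\infty)$, with $p$ inverted, is a finitely generated module over the
principal ideal domain $\cO[[\Gal(K_\infty/K)]][1/p]$. By Mazur's control theorem
(\cite{M}; \cite{G} Theorem 1.2), its fibers at the characters of finite order have
dimensions $r(\chi\psi)$. So its rank is at most $r(\chi)$, and all but finitely many fibers have
dimension equal to the rank.
\end{proof}

\appendix

\section{Character sums over primes}\label{appa}

Here we prove Propositions \ref{sieve} and \ref{regular}. The first combines the
Hal\'asz--Montgomery method with Linnik's device of raising a sum to a high power.

\begin{proof}[Proof of Proposition \ref{sieve}]
Constants in this proof depend only on $n$. Let $\theta_1,\dots,\theta_R$ be the characters in
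question. Class field theory and Minkowski's bound give $R\le Y^C$. For $A\ge2$ put
$$m_{rr'}:=\sum_\fa\theta_r(\fa)\overline{\theta_{r'}(\fa)}\,e^{-\N\fa/A}.$$
Then $m_{rr}\ll A(\log A)^n$. For $r\ne r'$, Mellin inversion and the convexity bound on the
line $\mathrm{Re}(s)=1/2$ give $m_{rr'}\ll Y^CA^{1/2}$, after increasing $C$ if necessary.

Take $A=(2P)^t$, with $t$ the least positive integer such that $A\ge Y^{4C}$. Then
$t\ll1+\log Y/\log P$, and $\sum_{r'}|m_{rr'}|\ll A(\log A)^n$. We can write
$$\Bigl(\sum_\fq z_\fq\theta(\fq)\Bigr)^t=\sum_{\N\fa\le A}\beta_\fa\theta(\fa),\qquad
\sum_\fa|\beta_\fa|^2\le t!\,(2nP)^t.$$
The operator norm of the Gram matrix $(m_{rr'})$ is at most its largest absolute row sum.
Hence
$$R\,(Pe^{-\ell^2})^{2t}\le\sum_r\Bigl|\sum_\fa\beta_\fa\theta_r(\fa)\Bigr|^2
\ll t!\,(2nP)^t(2P)^t(\log A)^n.$$
Since $\log t$ and $\log\log A$ are $O(\ell)$, this gives $\log R\ll t\ell^2$.
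\end{proof}

We will also use the prime ideal theorem in the following form (\cite{IK} Theorems 5.13
and 5.35). If $\theta$ is a nonreal Hecke character of finite order and conductor $\ff$, of a
fixed number field, then for some constant $a>0$ depending only on the field,
\begin{equation}\label{pnt}
\sum_{\N\fq\le x}\theta(\fq)\ll x\,(\log x\N\ff)^4\exp\Bigl(\frac{-a\log x}{\sqrt{\log x}+\log\N\ff}\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition \ref{regular}]
Fix a slot $\cP_i$ of size $P$ with $\log P\ge\ell^{30}$. Let $\gamma\in\Gal(L/k)$ represent its class,
and let $k'$ be the fixed field of $\gamma$. Call a Hecke character $\theta$ of $k'$
\emph{exceptional} if its order is divisible by $p$ and at most $p^{n_0}[L:k]$, and the sum
of $\theta(\fq)$ over the primes with norm in the interval of $\cP_i$ has absolute value at least
$Pe^{-\ell^2}$. Let $\Sigma$ consist of $S$ and the prime factors of $\fc/q_i$.

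We first show that if no exceptional character is unramified outside $\Sigma$, then $\Sigma$ is
regular for $\cP_i$. Let $A:=\Gal(\Omega_\Sigma/L)$ and $B:=\Gal(\Omega_\Sigma/k')$. The commutator subgroup of
$B$ is $(\gamma-1)A$, so the conjugacy classes of $B$ above $\gamma$ are fibers of $B\to B^{\mathrm{ab}}$.
Above each $q\in\cP_i$ lie the same number of primes of $k'$ of relative degree one with
Frobenius $\gamma$ in $L/k'$, and there are only $O(\sqrt P)$ primes of higher degree. Count these
primes in each class of $B$ by means of the characters of $B$. The characters trivial on $A$
give the expected count, which is at least $Pe^{-O(\ell)}$. The others have order divisible by
$p$, and contribute $O(Pe^{-\ell^2})$ in total. This proves the claim.

A character of bounded order, ramified outside $S$ only above a squarefree ideal
$\mathfrak d$, has $\log\N\ff\ll1+\log\N\mathfrak d$. The radical of $\fc_0$ has norm
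$\exp(O(\ell^{11}))$. So by \eqref{pnt}, no exceptional character is unramified outside $S$ and
$\fc_0$.

Let $I$ be a nonempty set of slots of the box, and $D:=\prod_{j\in I}P_j\ge\exp(\ell^{10})$. Consider
the exceptional characters that ramify above exactly one prime from each slot of $I$,
and otherwise only above $S$ and $\fc_0$. By Proposition \ref{sieve} their number is at most
$$\exp(O(\ell^2+\ell^{-28}\log D))\le D^{1/4}.$$
Each of them is unramified outside $\Sigma$ with probability at most
$\prod_{j\in I}|\cP_j|^{-1}\le D^{-1/2}$. Summing over the $e^{O(\ell)}$ choices of $I$ and $i$ gives $o(1)$.
\end{proof}

\section{The prime factors of a typical conductor}\label{appb}

Let $w$ be either the constant function $1$ on the ideals of $k$, or the function in the
proof of Theorem \ref{mainI}, extended by zero. In both cases $w$ is multiplicative and
bounded on prime powers. For $q\notin S$ the value $w(q)$ depends only on the Frobenius
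class in $\Gal(L/k)$, and it is positive if $e(q)\ge1$. Let $\bar w>0$ be its mean value over the
primes. By Wirsing's theorem,
\begin{equation}\label{W}
W(X):=\sum_{\N\fc\le X}w(\fc)\sim C_wX(\log X)^{\bar w-1},\qquad C_w>0.
\end{equation}

\begin{lem}\label{anatomy}
If $\alpha$ is small enough, then there are disjoint typical boxes, consisting of ideals of
norm at most $X$, whose total weight is $(1-o(1))W(X)$.
\end{lem}

\begin{proof}
For a set $\mathcal A$ of primes of norm at most $X$, let $\omega_{\mathcal A}(\fc)$ be the number of them
that divide $\fc$, and let $m_{\mathcal A}:=\sum_{q\in\mathcal A}w(q)/\N q$. The standard upper bound for sums
of nonnegative multiplicative functions (\cite{HT} Theorem 01) gives
$$\sum_{\N\fc\le X}w(\fc)z^{\omega_{\mathcal A}(\fc)}\ll W(X)\,e^{(z-1)m_{\mathcal A}}\qquad(z=2\text{ or }\tfrac12).$$
We have $m_{\mathcal A}\asymp\ell$ for the set of all primes, for the Kolyvagin primes in high slots,
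and for the silent primes of level $n_0$ in high slots. We have $m_{\mathcal A}=O(\log\ell)$ for the
primes of norm at most $2\exp(\ell^{30})$. So the three conditions of Definition \ref{boxdef}
hold outside a set of weight $o(W(X))$.

For each slot, $\sum_{q\in\cP}1/\N q\ll1/\log X$. Also
$W(X/m)\ll m^{-1}W(X)(\log X)^{\max(0,1-\bar w)}$. Hence the ideals divisible by $qq'$, with $q$ and
$q'$ (possibly equal) in one slot, have total weight
$\ll W(X)\,\ell\,(\log X)^{-\min(1,\bar w)}$.

Each remaining ideal lies in a unique box, which is typical. The norms in a typical box
vary by a factor $1+O(\ell/\log X)$. So by \eqref{W}, the boxes that contain ideals on both
sides of $X$ have total weight $o(W(X))$.
\end{proof}

\begin{lem}\label{levels}
Fix $n'$, and define $e$ by $p^e\le p^{-n'}\ell<p^{e+1}$. Apart from a proportion
$O(p^{-n'})+o(1)$, the ideals $\fc$ of norm at most $X$ satisfy:
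\begin{enumerate}
\item $\Gal(K[\fc]/K)$ has exponent at most $p^{n'}\ell$;
\item $\fc$ has $\gg p^{n'}$ silent prime factors of level $e$ in high slots.
\end{enumerate}
The constants implied by $O$ and $\gg$ are independent of $n'$.
\end{lem}

\begin{proof}
The exponent is at most the class number of $K$ times the largest exponent of an inertia
group. Above $S$ these exponents are at most $\sqrt\ell$, except for a proportion $o(1)$ of the
$\fc$. Above $q\notin S$ the exponent is at most $p^{e(q)}$. If $m\asymp p^{n'}\ell$ is a power of $p$, the
Brun--Titchmarsh inequality gives
$$\sum_{\N q\le X,\ \N q\equiv\pm1\ (m)}\frac1{\N q}\ll\frac\ell m+o(1),$$
where the last term accounts for the primes of degree greater than one. This proves (i).

By Definition \ref{primes}, some conjugacy class in $\Gal(K(M,\bmu_{p^{e+1}})/k)$ consists of
Frobenius elements of silent primes of level $e$. This group has order $O(p^e)$. Let $k'$ be
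the fixed field in $K(M)$ of an element of the class. Then $K(M,\bmu_{p^{e+1}})/k'$ is abelian.
Its characters have conductors of norm $\ell^{O(1)}$, and the real ones belong to a fixed
finite set. So \eqref{pnt} shows that the silent primes of level $e$ with
$2(\log X)^{2/3}\le\log\N q\le\frac14\log X$ satisfy
$$\sum\frac1{\N q}\gg p^{-e}\ell\ge p^{n'}.$$
Now (ii) follows from the Tur\'an--Kubilius inequality.
\end{proof}

\end{document}
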